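# Undirected Reachability with Quantifier-Free Updates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that reachability in undirected graphs can be maintained, under insertions and deletions of edges, by quantifier-free formulas over auxiliary relations. It therefore belongs to the class DynProp. No auxiliary functions, built-in order or precomputation are needed. The proof resembles a method from sets with atoms: computing with one representative of each orbit. Our method also maintains the presence of a fixed subgraph, such as a $k$-clique, under both kinds of changes.

## 1. Introduction

Dynamic complexity [5, 12] asks how much logic is needed to keep the answer to a query up to date while a database changes. For example, let $R$ relate the vertices that lie in the same component of an undirected graph. When an edge $ab$ is inserted, the new value of $R$ is defined without quantifiers:

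$$R(x,y)\ \lor\ \big(R(x,a)\land R(b,y)\big)\ \lor\ \big(R(x,b)\land R(a,y)\big).$$

Deletions are harder. The usual solution keeps a spanning forest and, when one of its edges is deleted, searches for a replacement. Patnaik and Immerman [12] performed this search with quantifiers, which places the query in the class DynFO. Hesse [10] performed it with auxiliary functions instead, which places the query in DynQF. He also introduced the class DynProp, where neither device is available, and showed that it contains reachability in directed graphs of out-degree at most one. To our knowledge, the case of undirected graphs has been open since then.

The difficulty is that a quantifier-free formula cannot refer to the replacement edge. It sees only the tuple being updated and the two ends of the deleted edge. One may store, in advance, facts about the edge that would replace $ab$. But those facts must be updated too, which calls for facts about two successive replacements, and so on. The arity seems to grow without bound. We show that this can be avoided.

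**Theorem 1.1.** *Reachability in undirected graphs is in DynProp. It is maintained, together with a spanning forest, by a program of arity at most 84 whose auxiliary relations are initially empty.*

Our method resembles the treatment of the $\mu$-calculus with atoms by Klin and Łełyk [11]. They observe that all stages of a fixpoint computation are supported by one finite set of atoms. The computation can therefore be carried out on finitely many orbits, with one representative of each. We treat the vertices visible to an update formula as such a support, and we keep one representative edge for each pair of orbits. A spanning forest may have no symmetries, so the main task is to find a substitute for its orbits. We construct one that is not disturbed when a replacement edge is added, wherever that edge lies.

Reachability has long been a test case in this area. Datta et al. [3] proved that it is in DynFO even for directed graphs. Gelade, Marquardt and Schwentick [8] showed that DynProp captures the regular languages on words, and that it does not contain alternating reachability. Zeume and Schwentick [14] proved that binary auxiliary relations do not suffice for directed reachability. Whether directed reachability is in DynProp is a question that we do not settle.

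Existential queries have had a similar status. They are in DynQF [8], and Zeume [13] determined the arity needed for $k$-clique in DynProp under insertions only. We know of no earlier DynProp program for $k$-clique that allows deletions. Theorem 4.1 provides one.

Several of our ingredients are known. Euler tours are a standard representation of dynamic forests [9], and Duan and Pettie [6] handle edge failures by asking which intervals of a tour are joined by edges. Our clusters form the Cartesian tree of a forest [4]. Partitions whose parts each depend on boundedly many parameters appear as distal cell decompositions [2]. What is new is the way tours and clusters are combined in Section 5, and the use of that combination to remove auxiliary functions. Our proofs do not rely on any of the cited results.

Section 2 recalls dynamic programs. Section 3 gives a general criterion for membership in DynProp, and Section 4 applies it to subgraph queries. Section 5 constructs the substitute for orbits, and Section 6 proves Theorem 1.1. Section 7 lists some remaining questions.

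## 2. Dynamic programs

A *graph* on a finite set $D$ is a symmetric, irreflexive relation $E\subseteq D^2$. A *change at* $(a,b)$, for $a\neq b$, is the insertion or the deletion of the edge $ab$. Inserting a present edge or deleting an absent one leaves the graph as it is.

**Definition 2.1 (Program).** A *quantifier-free dynamic program* has finitely many auxiliary relation symbols, possibly nullary. For each symbol $R$ and each of the two kinds of change, it has a quantifier-free *update formula* $\varphi_R(\bar x;a,b)$ over $E$, the auxiliary symbols and equality.

The program runs on any finite set $D$. At the start, $E$ and all auxiliary relations are empty. On a change at $(a,b)$, all auxiliary relations are simultaneously redefined by their update formulas, evaluated in the structure before the change.

The program *maintains* a query if a designated auxiliary relation always equals the result of the query. DynProp is the class of queries maintained by such programs. The *arity* of a program is the largest arity of its auxiliary symbols.

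The *reachability query* returns all pairs of distinct vertices that are joined by a path.

**Remark 2.2.** We may let the non-designated relations start with values defined by quantifier-free formulas over equality. Indeed, add a nullary flag that is set by the first change. While the flag is unset, the update formulas use those definitions in place of the stored relations.

## 3. Orbits and witnesses

Consider the ordered atoms $(\mathbb Q,<)$, as in [1, 11]. For a finite set $Y$ of atoms, the *$Y$-orbits* are the orbits of the automorphisms that fix $Y$ pointwise. They are the singletons of elements of $Y$ and the open intervals into which $Y$ cuts the line. They have three useful properties:

- there are finitely many of them, and they are refined when $Y$ grows;
- each is already an orbit for a subset of $Y$ with at most two elements;
- an operation supported by $Y$ treats all members of an orbit alike.

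The first and third properties let the model-checking algorithm of [11] work with representatives. The second will let us store all that we need about the representatives in relations of bounded arity. We now state this abstractly.

**Definition 3.1 (Scheme).** Fix a finite relational signature with arities at most $r$, where $r\geq2$. A *scheme* assigns to each finite set $D$ and each sequence of changes over $D$ a structure $\mathcal S$ on $D$, called the *state*. The relations of the initial state must be defined by fixed quantifier-free formulas over equality.

We write $\mathcal S|U$ for the substructure induced on $U$. We say that something is *determined by* $(\mathcal S|U,\bar z)$ if it is obtained from this structure, with the distinguished elements $\bar z$, by a rule that commutes with isomorphisms. The rule must be the same for all $D$ and all states.

**Definition 3.2 (Witness system).** A *witness system of width $d$* assigns to each state and each nonempty $Y\subseteq D$ a set $\mathrm{cl}(Y)$ with $Y\subseteq \mathrm{cl}(Y)\subseteq D$. In the initial state $\mathrm{cl}(Y)=Y$. For a tuple $\bar y$, we write $\mathrm{cl}(\bar y)$ for the closure of the set of its entries. We require the following, for some constant $m$.

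- **(W1)** $\mathrm{cl}(Y)=\bigcup_{\bar y\in Y^d}\mathrm{cl}(\bar y)$. In particular, $\mathrm{cl}$ is monotone.
- **(W2)** For $\bar y\in D^d$, the set $\mathrm{cl}(\bar y)$ has an enumeration $t_1(\bar y),\dots,t_m(\bar y)$, with repetitions allowed and with $t_1(\bar y)=y_1$. It is determined by $(\mathcal S|U,\bar y)$ for every $U\supseteq\mathrm{cl}(\bar y)$.

Further, let a change at $(a,b)$ lead from $\mathcal S$ to $\mathcal S'$, and use primes for objects in $\mathcal S'$.

- **(W3)** For every $U\supseteq\mathrm{cl}(\{a,b\})$, the structure $\mathcal S'|U$ is determined by $(\mathcal S|U,a,b)$ and the kind of change.
- **(W4)** If $a,b\in Y$, then $\mathrm{cl}'(Y)\subseteq\mathrm{cl}(Y)$.

Condition (W4) is what stops the arity from growing. Each new value of a function $t_j$ is an old value of one of these functions, so the functions never have to be nested.

**Theorem 3.3.** *If a scheme has a witness system of width $d$, then each of its relations that is initially empty is maintained by a quantifier-free dynamic program of arity at most $rd$.*

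*Proof.* Count equality among the relations of the scheme. For each relation $R$ of arity $s$ and all $j_1,\dots,j_s\leq m$, introduce an auxiliary relation of arity $sd$ with the intended meaning

$$R_{j_1\dots j_s}(\bar y_1,\dots,\bar y_s)\iff R\big(t_{j_1}(\bar y_1),\dots,t_{j_s}(\bar y_s)\big).$$

The *atomic type* of a nonempty tuple $\bar z$ records which auxiliary relations hold on which tuples of its entries.

This type describes $(\mathcal S|\mathrm{cl}(\bar z),\bar z)$ up to isomorphism. Indeed, by (W1) the elements of $\mathrm{cl}(\bar z)$ are named by the expressions $t_j(\bar y)$, where $\bar y$ ranges over $d$-tuples of entries of $\bar z$. The auxiliary relations for equality say which names denote the same element. The others say which relations hold. The entry $z_i$ is named by $t_1(z_i,\dots,z_i)$.

Consider a change at $(a,b)$. Put $\bar z=(\bar y_1,\dots,\bar y_s,a,b)$ and $U=\mathrm{cl}(\bar z)$. By (W3), the structure $(\mathcal S|U,\bar z)$ and the kind of change determine $\mathcal S'|U$. By (W1) and (W4),

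$$\mathrm{cl}'(\bar y_i)\subseteq\mathrm{cl}'(\bar z)\subseteq U .$$

So (W2), applied in $\mathcal S'$, determines each element $t'_{j_i}(\bar y_i)$ within $U$.

It follows that the new truth value of $R_{j_1\dots j_s}(\bar y_1,\dots,\bar y_s)$ depends only on the kind of change and the old atomic type of $\bar z$. There are finitely many such types, and each is defined by a quantifier-free formula. The disjunction of those that yield the value *true* is the required update formula.

In the initial state, $(\mathcal S|\mathrm{cl}(\bar z),\bar z)$ depends only on the equalities between the entries of $\bar z$. By (W2), the initial auxiliary relations are therefore definable from equality, and Remark 2.2 applies. Finally, $R$ itself is obtained from $R_{1\dots1}$ by repeating each argument $d$ times. If $R$ is initially empty, we keep a copy of it as the designated relation. ∎

## 4. Subgraph queries

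In our first application, the orbits of ordered atoms can be used directly.

**Theorem 4.1.** *Let $H$ be a graph with $h\geq2$ vertices, none of them isolated. The queries "$H$ is a subgraph" and "$H$ is an induced subgraph" are in DynProp, with arity at most $4h$.*

*Proof.* Call a vertex *active* if it has occurred in some change. As in [7], order the active vertices by their first occurrence, placing $a$ before $b$ if both first occur in a change at $(a,b)$. The state consists of $E$, the set of active vertices, this order, and a nullary relation holding the answer. Thus $r=2$.

The *cells* of $Y$ are the singletons of elements of $Y$, and the nonempty intervals into which $Y$ cuts the remaining active vertices. Consider $h$-tuples whose entries are active or in $Y$. Two such tuples are *equivalent* if corresponding entries lie in the same cells, and the tuples have the same equalities and edges between their entries.

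Equivalent tuples differ only in active entries, so each class has a lexicographically least member. Call it a *witness* for $Y$. Let $\mathrm{cl}(Y)$ consist of $Y$ and the entries of its witnesses. Initially $\mathrm{cl}(Y)=Y$. We check the four conditions with $d=2h$.

(W1) Classes are refined when $Y$ grows, so a witness for a subset of $Y$ is a witness for $Y$. Conversely, a class involves at most $h$ cells, and each is delimited by at most two elements of $Y$. It is therefore a class for some subset of $Y$ with at most $2h$ elements.

(W2) For $|Y|\leq d$, the number of classes is bounded. If $U\supseteq\mathrm{cl}(Y)$, a tuple from $U$ is a witness exactly when it is least among the equivalent tuples from $U$. To enumerate $\mathrm{cl}(\bar y)$, list $\bar y$, then the other elements in increasing order, and pad with $y_1$.

(W4) Let $a,b\in Y$. Newly active vertices belong to $Y$ and are placed last, so the cells do not change. Equivalent tuples contain $a$ and $b$ at the same positions, so the classes do not change either. Hence $\mathrm{cl}'(Y)=\mathrm{cl}(Y)$.

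(W3) The new edges, active vertices and order on $U$ are clearly determined. A copy of $H$ in the new graph consists of active vertices. Its class for $\{a,b\}$ has a witness, which is again a copy of $H$, and which lies in $\mathrm{cl}'(\{a,b\})\subseteq U$. So the new answer is determined as well.

Theorem 3.3 completes the proof. ∎

## 5. Marked forests

For reachability we need cells that respect the two sides of a forest edge. The intervals of an Euler tour do this, but a replacement edge splits them at unnamed places. We repair this with a hierarchy of subtrees.

### 5.1. Tours and clusters

Let $F$ be a forest on $D$. Its *trees* are the vertex sets of its components. Removing an edge splits its tree into two *sides*.

A *point* is either a pair $(v,v)$, which we identify with the vertex $v$, or a pair $(u,v)$ such that $uv$ is an edge of $F$. For $U\subseteq D$, let $P[U]$ be the set of points with both coordinates in $U$.

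**Definition 5.1.** A *marked forest* is a forest $F$ with the following data.

1. Each tree $T$ has a cyclic order on $P[T]$, its *tour*. For every edge $ab$ of $T$ with sides $A$ and $B$, the points $(a,b)$ and $(b,a)$ cut the tour into the two intervals $P[A]$ and $P[B]$.
2. There is a family of nonempty sets of vertices, called *clusters*, each connected in $F$. All singletons and all trees are clusters. Any two clusters are nested or disjoint. A cluster with more than one vertex is the disjoint union of two clusters, its *halves*.

A cluster properly contained in another lies in one of its halves, since otherwise it would contain both. We use two operations on marked forests.

**Cutting an edge $ab$.** Let $A$ and $B$ be its sides. Remove the edge, and restrict the tour to $P[A]$ and to $P[B]$. Replace each cluster $C\subseteq A\cup B$ by the nonempty sets among $C\cap A$ and $C\cap B$.

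The result is a marked forest. Intervals restrict to intervals, and intersections of subtrees are connected. The new clusters are still nested or disjoint. If $C\cap A$ has more than one vertex, choose $C$ minimal with this intersection. Then both halves of $C$ meet $A$, and they give the halves of $C\cap A$. The same holds for $B$.

**Linking along $(u,v)$.** Let $u$ and $v$ lie in different trees $A$ and $B$. Let $\alpha$ be the tour of $A$ read from $u$, and $\beta$ the tour of $B$ read from $v$. Add the edge $uv$, add the cluster $A\cup B$, and give the new tree the tour

$$\alpha\ \ (u,v)\ \ \beta\ \ (v,u).$$

The result is again a marked forest. The condition on tours is clear for the new edge. For an edge within $A$, all points added to the tour of $A$ form a block immediately before $u$. They thus fall in the interval of the side that contains $u$, as required. Edges within $B$ are symmetric.

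### 5.2. Cells

A nonempty set $Q$ of points of one tree cuts the rest of its tour into intervals, called the *gaps* of $Q$. Whether two points lie in the same gap depends only on the cyclic order of these two points and $Q$.

Fix a marked forest and a set $Y\subseteq D$. A vertex is *visible* from $Y$ if its tree meets $Y$. For a visible vertex $v$, let $C_Y(v)$ be the least cluster that contains $v$ and meets $Y$, and put

$$Z_Y(v)=Y\cap C_Y(v).$$

If $v\notin Y$, then by minimality the half of $C_Y(v)$ that contains $v$ is disjoint from $Y$.

**Definition 5.2.** For visible vertices $v$ and $w$, write $v\sim_Y w$ if $v=w$, or if all of the following hold:

- $v,w\notin Y$;
- $Z_Y(v)=Z_Y(w)$;
- $v$ and $w$ lie in the same gap of $P[Z_Y(v)]$.

The classes of this equivalence are the *cells* of $Y$.

Thus a vertex is compared only with those elements of $Y$ that it meets first on its way up the hierarchy. Each element of $Y$ forms a cell by itself. Every other cell is specified by a subset of $Y$ and the point where a gap begins. So the number of cells is bounded by a function of $|Y|$.

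We will use one observation twice. If $v\sim_Y w$, then $C_Y(v)$ and $C_Y(w)$ intersect, so they are nested. The larger of them contains $v$ and $w$, and its intersection with $Y$ is $Z_Y(v)$. We call it the *common cluster* of $v$ and $w$.

**Lemma 5.3.** *A cluster of visible vertices that is disjoint from $Y$ lies in one cell of $Y$.*

*Proof.* Enlarge it to a maximal cluster $C_2$ disjoint from $Y$. This is not a whole tree, so it is a half of some cluster $C=C_1\cup C_2$. Every $v\in C_2$ has $C_Y(v)=C$, and the set $Z=Y\cap C$ is contained in $C_1$.

Some edge of $F$ joins $C_1$ to $C_2$. Both halves are connected, so they lie on opposite sides of this edge. By Definition 5.1, $C_2$ lies in an interval of the tour that avoids $P[Z]$. ∎

The next two lemmas are the counterparts of the first two properties of orbits listed in Section 3.

**Lemma 5.4 (Refinement).** *If $Y\subseteq X$, then every cell of $Y$ is a union of cells of $X$.*

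*Proof.* Let $v$ be visible from $Y$, and let $v\sim_X w$ with $v\neq w$. Then $v,w\notin X$. Put $Z=Z_X(v)$.

If $Z\cap Y=\emptyset$, the common cluster of $v$ and $w$ for $X$ is disjoint from $Y$. Lemma 5.3 gives $v\sim_Y w$.

Otherwise $C_X(v)$ meets $Y$, and no smaller cluster containing $v$ does. So $C_Y(v)=C_X(v)$, and likewise for $w$. Hence $Z_Y(v)=Z_Y(w)=Z\cap Y$. Since $v$ and $w$ lie in one gap of $P[Z]$, they lie in one gap of its subset $P[Z\cap Y]$. ∎

**Lemma 5.5 (Small supports).** *Every cell of $Y$ is a cell of some $Y_0\subseteq Y$ with $|Y_0|\leq7$.*

*Proof.* For a cell $\{y\}$ with $y\in Y$, take $Y_0=\{y\}$. Otherwise choose a vertex $v$ in the cell and put $Z=Z_Y(v)$. Let $K$ be the least cluster containing $Z$. Since $K\subseteq C_Y(v)$, we have $K\cap Y=Z$. We put the following elements into $Y_0$.

- Two vertices $x,x'\in Z$ from different halves of $K$. If $|Z|=1$, take its element as both $x$ and $x'$. Every cluster that contains $x$ and $x'$ contains $K$.
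- The coordinates of the points $p,q\in P[Z]$ that delimit the gap of $v$. Possibly $p=q$.
- A vertex $z\in Y\setminus Z$ from the least cluster that contains $K$ and meets $Y\setminus Z$, if such a cluster exists.

The clusters containing $K$ form a chain. So each of them that omits $z$ meets $Y$ in exactly $Z$. If $z$ does not exist, this holds for all of them.

By Lemma 5.4, the cell of $v$ for $Y$ is contained in its cell for $Y_0$. For the converse, let $w\sim_{Y_0}v$ with $w\neq v$. Since $x\in C_Y(v)$, we have $C_{Y_0}(v)=C_Y(v)$. Therefore

$$Z_{Y_0}(w)=Z_{Y_0}(v)=Z\cap Y_0 .$$

The cluster $C=C_{Y_0}(w)$ thus contains $x$ and $x'$ and omits $z$. It follows that $C\cap Y=Z$.

The half of $C$ containing $w$ is disjoint from $Y_0$. The other half contains $x$ and $x'$, hence $K$, hence $Z$. So the half containing $w$ is disjoint from all of $Y$. This gives $w\notin Y$, $C_Y(w)=C$ and $Z_Y(w)=Z$.

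Finally, $p,q\in P[Z\cap Y_0]\subseteq P[Z]$. The gap of $v$ for $P[Z]$ is therefore also a gap of $P[Z\cap Y_0]$, and so it contains $w$. Hence $w\sim_Y v$. ∎

It remains to see that cells survive our two operations.

**Lemma 5.6 (Cutting).** *Let $ab$ be an edge of $F$ with $a,b\in Y$, and let $v\sim_Y w$. Then $v$ and $w$ are not on opposite sides of $ab$, and $v\sim_Y w$ still holds after $ab$ is cut.*

*Proof.* We may assume that $v\neq w$ and that both lie in the tree of $ab$. Put $Z=Z_Y(v)$.

If the common cluster of $v$ and $w$ does not contain both $a$ and $b$, then it lies on one side, because it is connected. Otherwise $a,b\in Z$, so $(a,b)$ and $(b,a)$ belong to $P[Z]$. Then $v$ and $w$ lie in the same interval between these two points. In both cases they lie on one side, say $A$, where $a\in A$.

The set $C_Y(v)\cap A$ meets $Y$: either $C_Y(v)\subseteq A$, or $C_Y(v)$ contains $a$. After the cut, every cluster containing $v$ has the form $C\cap A$ for an old cluster $C$ containing $v$. If it meets $Y$, then $C\supseteq C_Y(v)$. So the new value of $C_Y(v)$ is $C_Y(v)\cap A$, and the new value of $Z_Y(v)$ is $Z\cap A$. The same holds for $w$.

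The new tour is a restriction of the old one, and $P[Z\cap A]\subseteq P[Z]$. Hence $v$ and $w$ still lie in one gap. ∎

**Lemma 5.7 (Linking).** *Linking two trees that both meet $Y$ does not change the cells of $Y$, whichever pair of vertices is used.*

*Proof.* Let $v$ lie in one of the two trees, say $A$. Since $A$ meets $Y$, the added cluster is irrelevant to $C_Y(v)$. So $Z_Y(v)$ is unchanged and contained in $A$. The set $P[Z_Y(v)]$ is then also unchanged, and the new tour restricts to the old one on $P[A]$. Vertices in other trees are unaffected. ∎

In Lemma 5.7, the ends of the new edge need not belong to $Y$. This is what allows the replacement edge to remain unnamed.

## 6. Reachability

### 6.1. The scheme

A state consists of the graph $E$, a linear order on the ordered pairs in $E$ called *age*, and a marked spanning forest $F$ of $E$. It is represented by the following relations:

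- $E$ and $F$;
- the age order, of arity 4;
- $\mathrm{Conn}(x,y)$, saying that $x$ and $y$ are distinct vertices of one tree;
- $\mathrm{Cl}(x,y,z)$, saying that $x$ and $y$ lie in one tree and $z$ belongs to the least cluster containing them;
- $\mathrm{Cyc}$, of arity 6, saying that three distinct points of one tree occur in this order on its tour.

Thus $r=6$. Initially all trees are singletons, and all these relations are definable from equality.

A change that does not alter $E$ does not alter the state. The other changes are handled as follows.

- **Insertion of $ab$.** Add $(a,b)$ and then $(b,a)$ as the youngest pairs of $E$. If $a$ and $b$ lie in different trees, link along $(a,b)$.
- **Deletion of $ab$.** Remove both pairs from $E$. If $ab$ is an edge of $F$, cut it. If some remaining pair in $E$ joins its two sides, link along the oldest such pair, which we call the *replacement*.

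In both cases $F$ remains a spanning forest, so $\mathrm{Conn}$ is the result of the reachability query.

### 6.2. The witnesses

Consider the pairs in $E$ whose vertices are visible from $Y$. Two such pairs $(u,v)$ and $(u',v')$ are in the same *class* if $u\sim_Y u'$ and $v\sim_Y v'$. The oldest pair in each class is a *witness* for $Y$. Let $\mathrm{cl}(Y)$ consist of $Y$ and the vertices of its witnesses. Initially $\mathrm{cl}(Y)=Y$.

If $a,b\in Y$ and $ab$ is an edge, then $(a,b)$ and $(b,a)$ each form a class by themselves, because $\{a\}$ and $\{b\}$ are cells.

**Lemma 6.1.** *If the deletion of $ab$ uses a replacement, then that replacement is a witness for $\{a,b\}$ in the state before the deletion.*

*Proof.* By Lemma 5.6, every pair in the class of the replacement joins the two sides of $ab$. None of these pairs is $(a,b)$ or $(b,a)$. The replacement is therefore the oldest of them. ∎

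**Proposition 6.2.** *The operator $\mathrm{cl}$ is a witness system of width 14.*

*Proof.* We check the conditions of Definition 3.2.

**(W1)** By Lemma 5.4, classes are refined when $Y$ grows. So a witness for a subset of $Y$ is a witness for $Y$.

Conversely, let $(u,v)$ be a witness for $Y$. Apply Lemma 5.5 to the cells of $u$ and $v$, and let $Y_0$ be the union of the two resulting subsets of $Y$. Then $|Y_0|\leq14$. A cell of both $Y$ and a subset of $Y$ is, by Lemma 5.4, a cell of every set in between. So both cells are cells of $Y_0$. The pair $(u,v)$ thus has the same class for $Y_0$ as for $Y$, and it is a witness for $Y_0$.

**(W2)** Let $Y$ be the set of entries of $\bar y\in D^{14}$. The number of its cells, and hence of its witnesses, is bounded by a constant. Enumerate $\mathrm{cl}(\bar y)$ by listing $\bar y$, then the vertices of the witnesses in order of age, and padding with $y_1$.

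Let $U\supseteq\mathrm{cl}(\bar y)$. Visibility of a vertex $v\in U$ is read from $\mathrm{Conn}$ and equality. For a visible $v$, the set $Z_Y(v)$ consists of those $y\in Y$ such that $\mathrm{Cl}(v,y',y)$ holds for every $y'\in Y$ in the tree of $v$. The points of $P[Z_Y(v)]$ are read from $F$, and their gaps from $\mathrm{Cyc}$. So $(\mathcal S|U,\bar y)$ determines $\sim_Y$ on $U$.

All witnesses lie within $U$. Hence a pair within $U$ is a witness exactly when it is the oldest member of its class within $U$. This determines the enumeration.

**(W3)** Let $U\supseteq\mathrm{cl}(\{a,b\})$. The new values of $E$ and of the age order on $U$ are clearly determined, as is the case of the scheme that applies.

If $ab$ is an edge of $F$, then $\mathrm{Cyc}$ tells on which side of it each vertex of its tree lies. A cut removes $ab$ from $F$. From $\mathrm{Conn}$, $\mathrm{Cl}$ and $\mathrm{Cyc}$ it removes exactly the tuples that have vertices on both sides. For $\mathrm{Cl}$, this holds because the least new cluster containing two vertices of one side is the least old one intersected with that side.

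By Lemma 6.1, a replacement exists exactly when some remaining pair within $U$ joins the two sides, and then it is the oldest such pair. So in every case a link, if there is one, is made along a determined pair $(u,v)$ within $U$.

Let $A$ and $B$ be the linked trees. Their intersections with $U$ are known. The link has the following effects:

- $F$ gains the edge $uv$;
- $\mathrm{Conn}$ gains the pairs with one vertex in $A$ and the other in $B$;
- $\mathrm{Cl}$ gains the triples $(x,y,z)$ where $(x,y)$ is such a pair and $z\in A\cup B$;
- the new tour, restricted to $P[U]$, is obtained by splicing the old tours, restricted to $P[U]$, at $u$ and $v$.

Hence $\mathcal S'|U$ is determined.

**(W4)** Let $a,b\in Y$. The change leaves the set of vertices visible from $Y$ as it was. Any edge that is cut has both ends in $Y$. Any two trees that are linked both meet $Y$, since one contains $a$ and the other contains $b$. By Lemmas 5.6 and 5.7, every old cell of $Y$ is contained in a new cell of $Y$.

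Let $(u,v)$ be a witness for $Y$ after the change. If $\{u,v\}=\{a,b\}$, its vertices lie in $Y\subseteq\mathrm{cl}(Y)$. Otherwise $(u,v)$ was in $E$ before the change, and its old class contains neither $(a,b)$ nor $(b,a)$. All members of that class therefore remain in $E$, keep their relative ages, and belong to the new class of $(u,v)$.

Since $(u,v)$ is oldest in its new class, it was oldest in its old class. So it was already a witness, and $u,v\in\mathrm{cl}(Y)$. ∎

*Proof of Theorem 1.1.* The relations $\mathrm{Conn}$ and $F$ are initially empty. By Proposition 6.2 and Theorem 3.3, they are maintained by a quantifier-free dynamic program of arity at most $6\cdot14=84$. ∎

## 7. Future work

We end with three questions that our method raises.

**Directed graphs.** Our cells rely on a spanning forest, and we know of no counterpart for directed graphs. Directed reachability in DynProp remains open. Theorem 1.1 shows that a lower bound for it would have to use the direction of edges. Theorem 4.1 shows that it could not come from detecting a fixed undirected subgraph either.

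**Arity.** We made no attempt to optimise the bound 84. It is the product of the arity of $\mathrm{Cyc}$ and the number of vertices that support a pair of cells. The least arity that suffices for undirected reachability is unknown to us.

**Other forest algorithms.** Lemma 5.7 allows an unnamed edge to enter the forest, but Lemma 5.6 allows only a named edge to leave it. The usual algorithm for minimum spanning forests also removes unnamed edges. It would be interesting to know whether some other choice of cells supports that operation too.
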